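# The Kakimizu complexes of hyperbolic knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which simplicial complexes are Kakimizu complexes of hyperbolic knots in $S^3$. They are described by difference inequalities over noncrossing partition lattices of types A and B, and they include all alcoved polytopes. It follows that they are Cohen–Macaulay, and that knot Floer homology bounds the number of minimal genus Seifert surfaces of a hyperbolic knot.

## 1. Introduction

Let $K\subset S^3$ be a knot of genus $g$ with exterior $E$. The vertices of the Kakimizu complex $MS(K)$ are the isotopy classes of genus $g$ Seifert surfaces. Vertices span a simplex when they have disjoint representatives. For hyperbolic $K$, the best general results known are the following.

- $MS(K)$ is finite [Wi], connected [Ka], flag [Sc] and contractible [PS], and it is locally a lattice [Ha].
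- All maximal simplices have the same dimension (Agol–Zhang [AZ]).
- The diameter is at most $6g-4$ (Chen–Shen [CS], improving a quadratic bound of Pelayo and of Sakuma–Shackleton [SS]).
- If the dimension is $N-1\ge1$, then $\widehat{HFK}(K,g)$ has rank at least $2^N$ (Juhász [Ju]).

The complex itself has been determined only in special families, such as special arborescent links [Sa] and hyperbolic knots of genus one [VS]. We give a complete classification.

### Noncrossing polytopes

A *polygon* $P$ is a disc with $2k\ge4$ *corners* on its boundary, which divide the boundary into arcs labelled alternately lower and upper. It comes with a finite cyclic group $\Gamma_P$, possibly trivial, of label-preserving rotations. The chord joining the ends of a lower arc is a *bottom side*. The chord joining the ends of an upper arc is a *top side*. A top side and a bottom side are *adjacent* if they share a corner after a rotation in $\Gamma_P$.

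A *state* is a $\Gamma_P$-invariant perfect matching of the corners by disjoint chords. It cuts the disc into lower and upper regions. Order the states by inclusion of their lower parts. They form a lattice $NC(P)$, whose least element $\hat0$ consists of the bottom sides and whose greatest element $\hat1$ consists of the top sides. This is the noncrossing partition lattice of type $A_{k-1}$ if $\Gamma_P$ is trivial, and of type $B_{k/|\Gamma_P|}$ otherwise [Re].

Take polygons $P_1,\dots,P_r$, and let $N$ be the rank of $\Lambda=\prod NC(P_i)$. Let $\Lambda^\infty$ be the lattice of sequences $x=(x_m)_{m\in\mathbb Z}$ in $\Lambda$ with $x_m=\hat1$ for $m\ll0$ and $x_m=\hat0$ for $m\gg0$. Put $(\tau x)_m=x_{m-1}$, and call $x$ *decreasing* if $x\le\tau x$. For decreasing $x$, a top side $f$ and a bottom side $e$, put
$$h_f(x)=\max\{m: f\in x_m\},\qquad h_e(x)=\max\{m: e\notin x_m\}.$$

**Definition.** For each top side $f$ and bottom side $e$, taken up to rotation, choose an integer $\kappa_{fe}$. Require $\kappa_{fe}\ge1$ when $f$ and $e$ are adjacent. Let
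$$\mathcal P=\{x\text{ decreasing}:\ h_e(x)-h_f(x)\le\kappa_{fe}\text{ for all }f,e\}.$$
Let $\Delta(\mathcal P)$ be the flag complex with vertex set $\mathcal P/\tau$ and with edges given by $x<y<\tau x$. It is finite, of dimension at most $N-1$. If its dimension is $N-1$, we call it a *noncrossing polytope*.

If every $P_i$ is a square, the decreasing sequences are the points of $\mathbb Z^N$. Then $\Delta(\mathcal P)$ is the standard triangulation of an *alcoved polytope* $\{h_j-h_i\le\kappa_{ij}\}\subset\mathbb R^N/\mathbb R(1,\dots,1)$, as in [LP].

### Results

**Theorem A.** *A simplicial complex is isomorphic to the Kakimizu complex of a hyperbolic knot in $S^3$ if and only if it is isomorphic to a noncrossing polytope.*

The number of minimal genus Seifert surfaces can be infinite for satellite knots. For hyperbolic knots it is not bounded in terms of the genus [Ts]. Juhász's theorem bounds only disjoint families. We bound the total number.

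**Corollary B.** *Let $K$ be hyperbolic of genus $g$, and let $\rho=\operatorname{rank}\widehat{HFK}(K,g)$. Then $K$ has at most $\rho^{\log_2(42g)}$ minimal genus Seifert surfaces up to isotopy.*

**Corollary C.** *For hyperbolic $K$, the complex $MS(K)$ is Cohen–Macaulay, and each face of codimension one lies in at most four facets. If each lies in at most two, then $MS(K)$ is a triangulated alcoved polytope. Every alcoved polytope occurs.*

**Corollary D.** *The one-dimensional Kakimizu complexes of hyperbolic knots are exactly the paths, the subdivided stars with three legs, and the subdivided stars with four legs whose two shortest legs have equal length.*

Sections 3–6 prove necessity in Theorem A. Section 7 proves sufficiency, with no attempt to minimize the genus. Cutting and pasting in the infinite cyclic cover goes back to Kakimizu, and the lattice viewpoint is due to Haettel. Agol–Zhang studied the guts between consecutive surfaces, including solid torus guts. The main new step in the proof of necessity is to assemble these solid tori into canonical polygons, which give coordinates on the whole complex.

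## 2. Lattice preliminaries

Write $x\lessdot y$ if $y$ covers $x$. A chain of covers is *saturated*. It is *full* if, in addition, every element of the lattice lies between two of its members.

We regard an element of $\Lambda^\infty$ as a state of infinitely many polygons, one copy of each $P_i$ for each $m$. Two facts are immediate from the chord picture.

**(C1)** If $x\le y$, the region that is upper for $x$ and lower for $y$ consists of subpolygons $Q$, called *cells*. Their bottom sides are the *removed* chords $x\setminus y$, and their top sides are the *created* chords $y\setminus x$. The interval $[x,y]$ is $\prod NC(Q)$, with one factor for each orbit of cells, where $\Gamma_Q$ is the stabilizer of $Q$. For a cover there is one orbit: either a free orbit of squares or a central $2|\Gamma_P|$-gon. In particular, if a cover creates a top side and removes a bottom side, these sides are adjacent.

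**(C2)** The states containing a given top side form an upper set closed under meets. The states containing a given bottom side form a lower set closed under joins.

For a top side $f$ and a bottom side $e$, the *clause* $f\prec e$ is the condition "$f\in x$ or $e\in x$". By (C2), any set of clauses defines a sublattice of $\Lambda^\infty$. A clause is *proper* if its sides are not adjacent sides of one polygon. For decreasing $x$,
$$h_e(x)-h_f(x)\le\kappa\iff x\text{ satisfies }(f,m)\prec(e,m+\kappa)\text{ for all }m.\tag{1}$$

**Lemma 2.1.** *Consider a lattice whose intervals have finite length. For all distinct covers $b,c$ of an element $a$, fix two saturated chains from $a$ to $b\vee c$, one through $b$ and one through $c$.*

1. *Any two saturated chains with the same ends are related by exchanges of such pairs of subchains.*
2. *An order-preserving map $\phi$ to a lattice that preserves these joins $b\vee c$ preserves all joins.*

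*Proof.* Work in $[a,v]$ and use downward induction on $a$. For (1), suppose the chains begin with $b\ne c$. By induction we can make them follow the fixed chains to $b\vee c$ and agree afterwards.

For (2), let $a\lessdot b\le b'$ and $a\lessdot c\le c'$. By the hypothesis, and by induction at $b$ and at $c$,
$$\phi(b')\vee\phi(c')=\phi(b')\vee\phi(b\vee c)\vee\phi(c')=\phi(b'\vee c)\vee\phi(c')=\phi(b'\vee c').\qquad\square$$

**Lemma 2.2.** *Suppose $\mathcal M\subset\Lambda^\infty$ is defined by proper clauses and contains a full chain $(z^j)$ of $\Lambda^\infty$. Then any $y<y'$ in $\mathcal M$ are joined by a saturated chain of $\Lambda^\infty$ lying in $\mathcal M$.*

*Proof.* The elements $y^j=y\vee(y'\wedge z^j)\in\mathcal M$ increase from $y$ to $y'$. Let $f\prec e$ be a defining clause with $e\in y^{j-1}\setminus y^j$. By (C2), $e$ lies in neither $y'$ nor $z^j$. Hence $f\in y'$, and $f\in z^{j-1}$ by properness and (C1). So $f\in y^{j-1}$. It follows that the whole interval $[y^{j-1},y^j]$ lies in $\mathcal M$. ∎

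**Lemma 2.3.** *If $y<w$ are decreasing, then $w\wedge\tau y>y$.*

*Proof.* Otherwise the identity $w\wedge\tau^{k+1}y=w\wedge\tau(w\wedge\tau^ky)$ gives $w\wedge\tau^ky=y$ for all $k\ge1$. But $\tau^ky\ge w$ for large $k$. ∎

## 3. Levels

A fibred knot has one minimal genus Seifert surface, and a point is a noncrossing polytope. So in Sections 3–6 we assume that $K$ is hyperbolic and not fibred.

Let $\tilde E$ be the infinite cyclic cover, $\tau$ its deck transformation, and $\hat E$ the universal cover. Put $\Pi=\pi_1\tilde E$, based on the boundary. We use four facts.

**(F1)** $\tilde E$ is irreducible, $H_2(\tilde E)=0$, and $\Pi$ contains no $\mathbb Z^2$. Thus a torus in $\tilde E$ carrying a nontrivial loop bounds a solid torus. If $\gamma\in\Pi$ is nontrivial and nonperipheral, the normalizer of $\langle\gamma\rangle$ in $\pi_1E$ is cyclic.

**(F2)** A compact orientable surface in $\tilde E$ without sphere components, bounded by one longitude, has $\chi\le1-2g$. This is Gabai's theorem that singular genus equals genus [Ga1, §6].

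A *level* is a connected, properly embedded genus $g$ surface $A\subset\tilde E$ bounded by one longitude. It is incompressible, and it splits $\tilde E$ into a lower half $A^-$ and an upper half $A^+$.

**(F3)** A nonperipheral loop of a level $A$ is nonperipheral in $\tilde E$. Consequently, a nontrivial peripheral element preserves only one lift of $A$ to $\hat E$.

This is Fenley's theorem [Fe] for Seifert surfaces; here is the argument for levels. If it failed, the annulus theorem would give an embedded annulus from a nonperipheral curve of $A$ to $\partial\tilde E$, otherwise disjoint from $A$. Cut $A$ along the curve and attach two copies of the annulus. If the curve separates, this contradicts (F2). Otherwise, capping off gives a surface of genus $g-1$ homologous to the capped Seifert surface, in a finite cyclic cover of zero surgery on $K$. This is impossible, because zero surgery has a taut foliation with the capped Seifert surface as a leaf [Ga2].

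**(F4)** For a suitable metric on $E$, every isotopy class of levels has an embedded least-area representative. Such representatives are disjoint whenever their classes are distinct and have disjoint representatives. This follows from [FHS] and the appendix of [Sc], since any finitely many levels embed in a finite cyclic cover of $E$.

Let $\mathcal L$ be the set of isotopy classes of levels. We write $a,b,\dots$ for the classes of $A,B,\dots$. Put $a\le b$ if there are representatives with $A^-\subset B^-$, and let $M(a,b)$ be the *slab* between them.

Put $\Pi_a=\pi_1(A^-)\subset\Pi$. If $a\le b$ and $\Pi_a=\Pi_b$, then $\pi_1A\to\pi_1M(a,b)$ is onto. The slab is then a product [He, Theorem 10.2], so $a=b$. In particular, $\le$ is a partial order. Put $\mathcal L_0=\{a:a\le\tau a\}$.

Suppose $A$ and $B$ have disjoint boundaries and meet transversely in essential curves. These curves cut them into *patches*. The frontiers of $A^-\cap B^-$ and $A^+\cap B^+$ together use each patch once, and they contain no spheres. By (F2), each frontier consists of a level and some tori. We call these two levels the lower and upper *envelopes*.

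**Proposition 3.1.** *$\mathcal L$ is a lattice whose intervals have finite length. The complex $MS(K)$ is the flag complex on $\mathcal L_0/\tau$ with edges $a<b<\tau a$.*

*Proof.* Finite length is Haken finiteness. Any two classes have a common lower bound. If $c,c'<a,b$, use (F4) to place $C$ and $C'$ below both $A$ and $B$. Remove trivial curves of $A\cap B$ by isotopies across balls, which miss $C\cup C'$. The lower envelope then lies above $c,c'$ and below $a,b$. By finite length, meets exist. Joins are symmetric.

By (F4), a least-area representative of a class in $\mathcal L_0$ is disjoint from its translates, so it projects to a Seifert surface. Likewise, $a<b<\tau a$ gives disjoint Seifert surfaces. The converses are clear. Finally, Seifert surfaces with isotopic lifts are homotopic, and hence isotopic [Wa]. ∎

All statements in Sections 4–6 also hold upside down.

## 4. The structure of covers

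We use the characteristic submanifold theorem [JS, Jo] for a slab $M=M(a,b)$, relative to $A$ or to $A\cup B$. The characteristic submanifold has incompressible frontier and is unique up to isotopy. Its components are $I$-bundles and Seifert manifolds. Every essential singular annulus is homotopic into it, and every essential embedded annulus or $I$-bundle is isotopic into it.

Call an interval $[a,v]$ *toral* if
$$M(a,v)=W\cup(F\times I),$$
subject to the following conditions.

- $F\times0\subset A$ and $F\times1\subset V$, and every component of $F$ has negative Euler characteristic.
- $W$ is a disjoint union of solid tori. It meets $F\times I$ in vertical annuli and meets $A\cup V$ in essential annuli, called *faces*.
- Each lift to $\hat E$ of a component of $W$ has at least four lifted faces.

Such a lift is $Q\times\mathbb R$ for a polygon $Q$. The corners of $Q$ are the lifted vertical annuli, its sides are the lifted faces, and the deck group induces $\Gamma_Q$.

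A state $y$ of these polygons gives annuli in $W$. Together with $F\times\frac12$ they form a surface $T_y$ with $\chi=1-2g$. Every component of $T_y$ contains a component of $F$, so $T_y$ is a level by (F2).

**Lemma 4.1.** *For a toral interval, $y\mapsto T_y$ is an isomorphism $\prod NC(Q)\to[a,v]$, with one factor for each component of $W$. The product part $F\times I$ is determined by the interval.*

*Proof.* Let $T$ be a level in the slab that meets the vertical annuli minimally. Its components in $F\times I$ are horizontal sheets [Wa, §3].

Suppose some component of $F$ carries two sheets. Remove two adjacent sheets and insert the vertical annuli between their boundaries. This increases $\chi$ and creates no sphere, contradicting (F2). So each component carries exactly one sheet.

Thus $T\cap W$ consists of incompressible annuli, with one boundary curve on each vertical annulus. These annuli are isotopic to unions of Seifert fibres, so $T$ is isotopic to some $T_y$.

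The map clearly preserves order. Conversely, the universal cover of $V^-$ is a tree of lifts of $A^-$ and $W$. So two bottom sides of $Q$ lie in one lower region of $y$ exactly when the lifts of $A^-$ attached to them lie in one lift of $T_y^-$. That condition is determined monotonically by $\pi_1(T_y^-)$. Hence $T_y\le T_{y'}$ implies $y\le y'$.

Finally, a lift of the slab is a tree of lifts of $W$ and $F\times I$, and two sides of a polygon share at most one corner. So the lifts of components of $F\times I$ correspond exactly to the pairs of lifted boundary levels with noncyclic common stabilizer. This determines them and their stabilizers. ∎

A *return annulus* for $A$ in a slab is an essential singular annulus with both boundary curves on $A$. There is none in $M(a,b)$ exactly when $\Pi_a$ is malnormal in $\Pi_b$.

**Lemma 4.2.** *For $a\le t$ there is a toral interval $[a,v]\subset[a,t]$, possibly trivial, such that every return annulus for $A$ in $M(a,t)$ is homotopic into its solid tori $W$. Every toral cover $a\lessdot b\le t$ satisfies $b\le v$.*

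*Proof.* Let $W$ consist of the components of the characteristic submanifold of $(M(a,t),A)$ that contain return annuli. None is an $I$-bundle over a surface of negative Euler characteristic, because adding it to $A^-$ would give a frontier contradicting (F2). By (F1), all the components are solid tori. By (F3), they meet $A$ in nonperipheral annuli.

If $A\setminus W$ has an annular component, add a collar of it to $W$ and fill in any compact complementary regions. By (F1), the result is again a union of solid tori. Repeat until no annular component remains.

The frontier of $A^-\cup W$ has $\chi=1-2g$ and no torus component. It is therefore a level $V$, and $[a,v]$ is toral.

For a toral cover $a\lessdot b$, (C1) shows that $B^-$ is obtained from $A^-$ by adding a neighbourhood of one embedded return annulus and filling in compact regions. Isotoping this annulus into $W$ gives $b\le v$. ∎

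Thus a cover with a return annulus for either of its ends is toral. Call all other covers *rigid*.

For a rigid cover $a\lessdot b$, the characteristic submanifold of $(M(a,b),A\cup B)$ contains no return annuli. So it is a product $F\times I$ running from $A$ to $B$. The closure $G$ of its complement is the *guts*. The *piece* of a cover is its solid torus if it is toral, and its guts if it is rigid.

**Lemma 4.3.** *Two rigid covers on one chain never have isotopic guts.*

*Proof.* It suffices to show that the guts of $a\lessdot b$ cannot be homotoped into $A^-$. Suppose that they can. Let $\hat G$ be a lift of a component of $G$, lying in a lift $\hat M$ of the slab. Its stabilizer preserves a lift of $A$ in $\partial\hat M$. Every lift of $A$ meeting $\hat G$ is preserved by a nontrivial element of this stabilizer. Since there are no return annuli, $\hat G$ meets only one lift of $A$.

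The same is true of each lifted product component. So $\partial\hat M$ contains only one lift of $A$. Then $\Pi_a=\Pi_b$, a contradiction. ∎

**Lemma 4.4.** *Let $b\ne c$ cover $a$, and put $v=b\vee c$. If both covers are toral, then $[a,v]$ is toral. Otherwise $a,b,c,v$ form a* square*, in the following sense. The slab $M(a,v)$ is the union of a product and disjoint copies of the pieces of $a\lessdot b$ and $a\lessdot c$. Moreover $c\lessdot v$ and $b\lessdot v$, and these covers have those same pieces, respectively.*

*Proof.* The first assertion is Lemma 4.2. Suppose $a\lessdot b$ is rigid. For now, let $c>a$ be any class with $c\not\ge b$.

Choose $B,C\subset A^+$ meeting minimally. The usual disc and boundary-collar isotopies, with (F3), show that no intersection curve is trivial or peripheral. The lower envelope $U$ represents $a$, since $b\wedge c=a$.

No patch of $C$ below $B$ is an annulus: by rigidity it would be parallel into $B$ and could be removed. Hence the lower frontier has no tori and equals $U$.

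No patch $\beta$ of $B$ above $C$ is an annulus either. By rigidity, its boundary curves would cobound an annulus in $U$. That annulus contains no patch of $C$, so it is a patch of $B$. Together with $\beta$ it would form a closed component of $B$. Hence the upper frontier is also a single level $V$.

Let $X$ be the region above $C$ and below $B$, and let $Y$ be the region above $B$ and below $C$. After the intersection curves are widened to vertical annuli, the slab between $U$ and $V$ is $X\cup Y$. By van Kampen's theorem, $\pi_1(V^-)=\Pi_b*_{\Pi_a}\Pi_c$. Since $b\vee c$ lies below $V$ and its group contains both factors, $V$ represents $v=b\vee c$. Thus
$$\Pi_{b\vee c}=\Pi_b*_{\Pi_a}\Pi_c.\tag{2}$$

If $c\le t<v$, then (2) also holds with $t$ in place of $c$. Normal forms then give $\Pi_t=\Pi_c$, so $c\lessdot v$. Since $\Pi_a$ is malnormal in $\Pi_b$, the group $\Pi_c$ is malnormal in (2). So $c\lessdot v$ is rigid. Both $M(a,b)$ and $M(c,v)$ consist of $X$ and a product, so they have the same guts, lying in $X$.

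Now let $c$ cover $a$. If this cover is rigid, argue symmetrically. If it is toral, write $M(a,c)=W\cup(F\times I)$. Neither $X\cap U$ nor $X\cap V$ has annular components. So the product over $X\cap U$ can be isotoped into $F\times I$. Replacing it by the product over $X\cap V$ gives a toral decomposition of $M(b,v)$ with the same $W$. By Lemma 4.1, $b\lessdot v$. ∎

Lemmas 2.1 and 4.4 give the following.

**(★)** Saturated chains with the same ends are related by moves across toral intervals and squares.

## 5. Coordinates

### Threads

A *line* of $a$ is an oriented lift to $\hat E$ of an essential nonperipheral simple closed curve in $A$, taken up to isotopy. Its *translation* is the element of $\Pi$ that moves it forward once around the curve. A line is determined by its translation and the lift of $A$ containing it. Two lines of $a$ *cross* if their closed curves cannot be made disjoint.

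Let $a\lessdot b$ have product part $F\times I$. A line whose curve is isotopic into $F\times0$ is *transported* up the product to a line of $b$. For a rigid cover the result is unambiguous, because there are no return annuli. For a toral cover there is a choice only when the curve is parallel to a face. In that case we use the part of $F$ on its left, and we call the line *active*.

The active lines correspond to the corners of the lifted polygons, and the two ends of a side are reverses of each other. For inactive lines, transport commutes with reversal. Transport is injective, preserves translations, and preserves whether two lines cross. Its inverse is the same construction upside down.

A *thread* is a class of the equivalence relation on lines generated by transport. It is *visible* at $a$ if it contains a line of $a$.

**Lemma 5.1.** *Composite transport along a saturated chain, including its domain, depends only on the ends of the chain. So does the set of threads that are active on the chain. A thread has at most one line at each level, and the levels where it is visible form a convex sublattice.*

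*Proof.* In a toral interval, a line crossing a bottom face is transported only until a face that it crosses is removed. Every bottom face is eventually removed. All other lines are transported through $F\times I$, and the threads that become active are the corners of $W$. Similarly, in a square the surviving lines are those missing both pieces, and the active ones are the corners of the solid torus, if there is one. These descriptions do not depend on the chain, so (★) gives the first two assertions.

They also show that a line transported to two covers $b,c$ of $a$ is transported to $b\vee c$. In the toral case this uses (C2): every face removed in $b\vee c$ is removed in $b$ or in $c$.

Now apply Newman's diamond lemma inside an interval of finite length. It shows that any two lines of a thread can be transported upward to a common line. The same holds downward. Injectivity and chain independence give the remaining assertions. ∎

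### Assembling the polygons

Call a thread a *corner* if it is active at some cover. By Lemma 5.1, it is then active on every full chain.

Fix a $\tau$-invariant full chain, and consider the lifted polygons of all its toral covers. Glue a top side of one to a bottom side of a later one whenever its lines are transported there without being active in between.

The gluing graph is a forest. Indeed, distinct sides of a lifted polygon lie in distinct lifted levels. So a path without backtracking in the gluing graph gives such a path in the tree dual to the lifted levels of the chain.

Each component is finite. All its lines have translation $\gamma^{\pm1}$ for one element $\gamma$, which preserves each of its polygons. There are finitely many $\pi_1E$-orbits of lifted polygons. An element carrying one polygon of the component to another normalizes $\langle\gamma\rangle$. By (F1) and (F3), $\langle\gamma\rangle$ has finite index in its normalizer, which proves finiteness.

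The union of a component is therefore a polygon $P$ whose corners are threads. Its stabilizer centralizes $\gamma$, while adjacent corners have inverse translations. So the stabilizer acts through a finite group $\Gamma_P$ of rotations.

Each level $a$ of the chain gives a state $x_P(a)$, in which the polygons that occur before $a$ are lower. Explicitly, the partner of a corner is its reverse just before its next active cover, or just after its previous active cover. These agree when both exist.

This rule makes sense on any saturated chain through $a$ on which the corner is active. It is unchanged when the chain is extended. It is also unchanged by a move (★) above or below $a$, because a corner that is active during the move is visible throughout it. Hence $x_P(a)$ is defined for every $a\in\mathcal L$, independently of the chain. The polygon $P$ is also independent of the chain, since its initial and final matchings determine it.

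For each isotopy class of guts $G$, add a *formal* polygon $P_G$ with four corners. By (★) and Lemma 4.3, $G$ occurs exactly once on each full chain. Put $x_{P_G}(a)=\hat1$ if it occurs below $a$, and $x_{P_G}(a)=\hat0$ otherwise.

The map $\tau$ permutes the polygons, taken modulo $\Pi$, with finitely many orbits. The action is free, since each polygon changes state at a finite nonempty set of covers of the invariant chain. Choosing orbit representatives $P_1,\dots,P_r$ gives an equivariant map $x:\mathcal L\to\Lambda^\infty$.

**Proposition 5.2.** *The map $x$ is a cover-preserving lattice embedding. It maps each toral interval onto a whole interval of $\Lambda^\infty$.*

*Proof.* Along a chain through a toral interval $[a,v]$, the polygons of the covers glue up to the polygons $Q$ of Lemma 4.1. These are therefore the cells between $x(a)$ and $x(v)$. The last assertion follows from (C1).

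A rigid cover changes one formal coordinate, and a square changes two different coordinates. So $x$ preserves covers and the joins in Lemma 4.4. By Lemma 2.1 it preserves all joins, and symmetrically all meets. It is strictly increasing, so it is injective. ∎

From now on we identify $\mathcal L$ with its image.

## 6. The inequalities

A chord of $a$ is *visible* if its corners are visible at $a$. For a formal polygon $P_G$, the bottom sides are visible if $a$ has an upper cover with guts $G$. The top sides are visible if $a$ has such a lower cover.

A chord is visible just after it is created and just before it is removed. So an invisible chord must be a side. The levels containing a given side as a visible chord form a convex sublattice. This follows from Lemma 5.1 and (C2), or from Proposition 5.2 in the formal case.

**Lemma 6.1.** *Let $a\in\mathcal L$ and let $a\lessdot y$ in $\Lambda^\infty$. If all chords of $a\setminus y$ are visible at $a$, then $y\in\mathcal L$.*

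*Proof.* The formal case is the definition. Otherwise, let $Q$ be a cell between $a$ and $y$. Its bottom sides are lines of $a$ with a common translation, up to inversion. They lie in distinct lifts of $A$. They are connected through the glued polygons above $a$, so these lifts bound one lift of $M(a,t)$ for large $t$.

Any two of these sides are therefore joined by a return annulus. By Lemma 4.2, they are all sides of one lifted solid torus of a toral interval $[a,v]$. Hence $y\le v$, and Proposition 5.2 applies. ∎

Call a clause *valid* if it is proper and holds throughout $\mathcal L$.

**Lemma 6.2.** *Let $a\lessdot b$ in $\mathcal L$. Suppose a bottom side $e\in b$ is visible at $b$ but not at $a$. Then $f\prec e$ is valid for some top side $f\in b\setminus a$.*

*Proof.* Properness is automatic, since both sides will belong to $b$.

Suppose $t\in\mathcal L$ does not contain $e$. Then $e$ is a visible chord at some level below $t$. Taking the meet of that level with $b$ gives $u\le t\wedge b$ such that $e$ is visible throughout $[u,b]$.

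*Case 1: the cover is rigid.* Let $f$ be a top side of its formal polygon. By convexity, $u\not\le a$. Hence $f\in u$, and so $f\in t$.

*Case 2: the cover is toral and $e$ is not formal.* Since $e$ is not transported downward, it crosses a chord $f\in b\setminus a$. Two crossing chords cannot both be removed later on a chain: at the first removal both would be transported, and so they would be disjoint. The side $e$ is eventually removed, so $f$ never is. Thus $f$ is a top side.

If $f\notin t$, then $f$ is created at a cover in $[u,b]$. The side $e$ is transported through that cover, so it does not cross $f$ there, or at $b$. This is a contradiction, so $f\in t$.

*Case 3: the cover is toral and $e$ is formal.* Let $b\lessdot c$ be the rigid cover removing $e$. Suppose all chords of $b\setminus a$ are visible at $c$. Then Lemma 6.1, upside down, allows us to undo the toral move at $c$. This makes $e$ visible at $a$, a contradiction.

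So some $f\in b\setminus a$ is visible at $b$ but not at $c$. It must be a top side, and Case 1 upside down gives $f\prec e$. ∎

**Theorem 6.3.** *$\mathcal L$ is the set of all elements of $\Lambda^\infty$ that satisfy the valid clauses.*

*Proof.* Suppose $y\notin\mathcal L$ satisfies them. Let $a$ be the greatest element of $\mathcal L$ below $y$. Choose $v\ge a$ in $\mathcal L$ minimal such that $v\wedge y>a$. Choose $y'\in\Lambda^\infty$ with $a\lessdot y'\le v\wedge y$.

Since $y'\notin\mathcal L$, Lemma 6.1 gives an invisible chord $e\in a\setminus y'$. It is a bottom side, and it lies in neither $y$ nor $v$. On a saturated chain from $a$ to $v$, it first becomes visible at a cover $a'\lessdot b'$ with $e\in b'$. In particular $b'<v$.

Lemma 6.2 gives a top side $f\in b'\setminus a'$ with $f\prec e$ valid. Then $f\in y$. Hence $f\in b'\wedge y$, which equals $a$ by the minimality of $v$. This contradicts $f\notin a'$. ∎

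**Proof of necessity in Theorem A.** Let $\kappa_{fe}$ be the maximum of $h_e-h_f$ on the finite set $\mathcal L_0/\tau$. For adjacent sides this maximum is nonnegative; raise it to $1$ if it is $0$. The resulting set $\mathcal P$ contains $\mathcal L_0$.

All translates of a valid clause $(f,m)\prec(e,m+\kappa)$ are valid. So (1) and properness give $\kappa\ge\kappa_{fe}$. Hence $\mathcal P$ satisfies every valid clause, and Theorem 6.3 gives $\mathcal P=\mathcal L_0$.

By Proposition 5.2, a saturated chain from $a$ to $\tau a$ has length $N$. So $MS(K)=\Delta(\mathcal P)$ has dimension $N-1$. ∎

## 7. Realization

Let $\Delta(\mathcal P)$ be a noncrossing polytope. Fix a saturated chain $z=z^0\lessdot\dots\lessdot z^N=\tau z$ in $\mathcal P$, and extend it periodically. Put
$$n_{fe}=\kappa_{fe}-h_e(z)+h_f(z)\ge0,$$
and fix an integer $L>\max n_{fe}$.

For each $P_i$, form the mapping torus of a generator of $\Gamma_{P_i}$ acting on the convex hull of the corners. Widen each corner circle to an annulus. Along it attach a *page* $\Theta\times I$, by one vertical boundary annulus, where $\Theta$ is a twice-holed torus. The result is a handlebody, which we call a *book*.

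Each chord gives a surface in the book, consisting of an annulus and two copies of $\Theta$. We denote this surface by the same letter as the chord. Its *core* is the core of the annulus.

A *model* for $\mathcal P$ consists of a knot $K\subset S^3$, a Seifert surface $S$, disjoint copies of the books in $E$, and a nonsingular flow outside the books. We require the following.

**(M1)** The flow leaves the books through their top sides and enters them through their bottom sides. It is tangent to the rest of their boundary and to $\partial E$. It is positively transverse to $S$, and every half-infinite orbit meets $S$.

**(M2)** For each $m$, the surface $S$ meets the books in one copy of each chord of $z_m$ that is not a side, and it meets them nowhere else. These copies are nested in order and co-oriented from lower to upper.

**(M3)** Call an orbit *short* if it meets $S$ fewer than $L$ times. For each pair $f,e$, every short orbit from $f$ to $e$ meets $S$ exactly $n_{fe}$ times. Projected along these orbits, the cores of $f$ and $e$ cross exactly once.

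We first compute the Kakimizu complex of a hyperbolic model, and then construct one.

### The complex of a model

Lift the model to $\tilde E$. Consider a compact surface $T$, bounded by one longitude, that separates the ends. Call it *standard* for $y\in\Lambda^\infty$ if:

- in each lifted book it realizes $y$, with lower regions below it, after the chords that are sides have been pushed off the book;
- outside the books it is positively transverse to the flow.

Index the lifted books so that a fixed lift of $S$ is standard for $z$.

In this subsection, write $f\prec e$ when an orbit runs from the lifted side $f$ to the lifted side $e$. Let $\mathcal M\subset\Lambda^\infty$ be defined by these clauses. By (1), an orbit meeting $S$ exactly $n$ times imposes the inequality
$$h_e-h_f\le n+h_e(z)-h_f(z)$$
on decreasing states. By (M3), the decreasing elements of $\mathcal M$ are therefore exactly $\mathcal P$. All the clauses are proper, so Lemma 2.2 applies to $\mathcal M$.

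**Lemma 7.1.** *In any model, $S$ has minimal genus. Every $y\in\mathcal M$ has a standard level $T_y$, unique up to sliding along the flow. Each cover in $\mathcal M$ gives a toral slab whose polygon is the cell of that cover.*

*Proof.* A standard surface meets each orbit at most once, and $y$ determines which orbits it meets. This gives uniqueness.

Suppose $T_y$ exists and $y\lessdot y'$ in $\mathcal M$. Let $e$ be a removed bottom side. Every $f\prec e$ belongs to $y'$, and hence to $y$ by properness. So all backward orbits from $e$ meet $T_y$, and we can slide $T_y$ to contain $e$. Do this for all removed bottom sides. Then replace the bottom of the cell by its top, and push off any sides. This gives $T_{y'}$. The slab between the two surfaces is the union of a product and the solid torus over the cell.

The same construction works downward. By Lemma 2.2, all the surfaces $T_y$ exist, and they have the same Euler characteristic.

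Following the chain $(z^j)$, we see that $E$ cut along $S$ decomposes into products and solid tori with nonmeridional essential sutures. These are taut, so $E$ cut along $S$ is taut [Ga1, §3]. Thus $S$ has minimal genus. A newly created closed component of a $T_y$ would contain a copy of $\Theta$, contradicting (F2). So each $T_y$ is a level. The pages also ensure that the faces are essential and that the product parts have no annular components. ∎

**Proposition 7.2.** *If the knot of a model is hyperbolic, then $MS(K)\cong\Delta(\mathcal P)$.*

*Proof.* We first identify the coordinates of Section 5.

Let $s$ be a corner between a bottom side $e$ and a top side $f$. Call $s$ *exposed* at $y\in\mathcal M$ if $y$ contains every $f'$ with $f'\prec e$ and every $e'$ with $f\prec e'$. In that case $T_y$ can be slid to contain the chord at $s$. So $s$ determines a line, oriented with its page on the left.

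The states where $s$ is exposed form a convex sublattice, which is connected by covers by Lemma 2.2. Across each such cover, the page of $s$ lies in the product part. Hence $s$ determines a single thread. The pages prevent the cores of distinct chords from being parallel. So, while $s$ is exposed, this thread is active exactly when $s$ is a corner of the cell.

Along the chain $(z^j)$, the cells therefore glue up to the given polygons. There is no further gluing. Indeed, a top side $f$ remains exposed until the first removal of a side $e$ with $f\prec e$. The orbits to this $e$ are short, since otherwise a lower translate of $e$ would have come first. By (M3), $f$ crosses $e$, so $f$ is transported no further.

There are no rigid covers, because this full chain has none. Thus the polygons of $K$ are the given ones. Induction along covers now shows that $T_y$ has coordinates $y$. So $\mathcal M\subset\mathcal L$ and $\mathcal P\subset\mathcal L_0$.

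Suppose $w\in\mathcal L_0\setminus\mathcal P$, and let $y$ be the greatest element of $\mathcal P$ below $w$. By Lemma 2.3 there is a cover $y\lessdot y'\le w\wedge\tau y$ in $\mathcal L$. The state $y'$ is decreasing and is not in $\mathcal P$, so it violates a clause $f\prec e$ of $\mathcal M$. Hence $f\notin y$, the side $e$ is a visible chord of $y$, and $e\notin\tau y$.

Follow a saturated chain in $\mathcal M$ from $y$ to $\tau y$. Before $e$ is removed, some cover $u\lessdot u'$ creates the last missing side $f'\prec e$. The orbits from $f'$ to $e$ are short. Otherwise the clause between $\tau f'$ and $e$ would also hold on $\mathcal P$, and applying it to $\tau y$ would give $f'\in y$.

At $u'$, both $f'$ and $e$ are exposed, and they cross once. So $e$ is visible at $u'$ but not at $u$. Since it is visible at $y\le u$, this contradicts convexity. Hence $\mathcal L_0=\mathcal P$. ∎

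### Constructing a hyperbolic model

**Proposition 7.3.** *Every noncrossing polytope has a model whose knot is hyperbolic.*

*Proof.* **Step 1: a partial model.** Attach a *leg* $(\text{side})\times[0,L]$ to each side of each book, with the flow along the second factor. Let $\Sigma$ consist of the chords required by (M2) and the *sheets* $(\text{side})\times\{1,\dots,L\}$. At each corner, the free annulus of the page and the vertical boundaries of two legs form a *wall*. It is ruled by orbits and crossed by circles of $\partial\Sigma$.

For each pair $f,e$, choose rectangles $r\subset f$ and $r'\subset e$ that run from wall to wall and cross the cores once. Choose all the rectangles disjoint, with their ends on disjoint sets of wall orbits.

Join the two ends of $r$ to the two ends of $r'$ by two flow boxes $(\text{band})\times[0,L]$. Glue them to the walls along orbits, respecting orientations. Arrange that the bands at heights $0,\dots,L$ meet consecutive wall circles, and that band $0$ joins the circle just below $f$ to the $(n_{fe}+1)$-st sheet below $e$. Add these bands to $\Sigma$.

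Between heights $0$ and $1$ there is an annulus transverse to the flow and disjoint from $\Sigma$. It passes just above $r$, along one box, across the leg of $e$ under $r'$, and back along the other box. Cut along this annulus and reglue by a Dehn twist. Call the resulting manifold $Y$.

An orbit leaving $f$ passes through at most one twist. It then either reaches a side $e$ after $n_{fe}$ sheets, or crosses $\Sigma$ at least $L$ times in a leg or a box. The twist makes the cores of $f$ and $e$ cross once. So (M3) holds in any completion of $Y$.

Before the twists, the manifold is a handlebody. The twisting curves are simultaneously parallel into its boundary, and each passes once through a box of its own. They are therefore cores of distinct solid torus summands, and $Y$ is also a handlebody.

**Step 2: completion in $S^3$.** Attach collars and bands to $\Sigma$ to obtain a connected oriented surface $S$ with one boundary component. Arrange that $S\setminus\Sigma$ is connected and has positive genus. A thickening of $Y\cup S$ is a handlebody. Embed it in $S^3$ and put $K=\partial S$.

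Then $E$ cut along $S$ is $X\cup X'$, glued along vertical annuli, where $X$ is $Y$ cut along $\Sigma$. The manifold $X'$ is a connected cobordism between connected surfaces of equal Euler characteristic, and it is a product on the boundary. If $X'$ is a product, the flow extends and we have a model. We achieve this without changing $Y$.

Build $X'$ from its lower end using $k$ one-handles followed by $k$ two-handles. Slide the feet of the one-handles into $S\setminus\Sigma$, and add the corresponding tubes to $S$. The new $X'$ consists of the two-handles followed by the one-handles, with a connected surface in between. It is therefore obtained from a product by surface-framed surgery on $k$ curves, which we place on distinct levels.

Undo these surgeries temporarily. Taking the connected sum of $K$ with a figure-eight knot leaves the ambient manifold unchanged and keeps $X'$ a product. It adds to $S$ a one-holed torus containing nonseparating unknots $u_\pm$ with surface framings $\pm1$.

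Use one such summand for each surgery curve, and band the curve to $u_+$ within its level. This does not change the link in the ambient manifold, but it changes each surface framing by one. The required surgeries are now Dehn twists on levels. Performing them restores $S^3$ and leaves $X'$ a product $R\times I$.

**Step 3: hyperbolicity.** Choose properly embedded arcs $\eta_j\subset R$, with distinct ends on $K$, that cross pairwise at most once. Require that, after their ends are shortened slightly, they cut $R$ into discs and boundary collars. A cut system together with a chain of short arcs around $K$ will do.

Add a figure-eight summand at each end of each arc. Let $\epsilon_j$ be the band sum of $u_+$ and $u_-$ along $\eta_j$, and place these curves on distinct levels in a collar of $S$. They bound disjoint discs in $S^3$ and have surface framing zero. So $1/q$ surgery on all of them preserves $S^3$ and changes the flow only by Dehn twists in $R$, as in [St]. It gives another model.

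By Thurston's Dehn surgery theorem [Th], it suffices to show that the exterior $E'$ of $K\cup\bigcup\epsilon_j$ is hyperbolic. Cut $E'$ along parallel copies of $S$. This gives one block for each $\epsilon_j$ and a main block $X\cup(R\times I)$. By Lemma 7.1, the copies of $S$ are incompressible and $E'$ is irreducible. It is not Seifert fibred, since $S$ has negative Euler characteristic and misses a boundary torus. By hyperbolization [Th], it remains to exclude essential tori.

Let $T$ be an incompressible torus meeting the copies of $S$ minimally. If it lies in the block of $\epsilon_j$, it is boundary parallel. It cannot lie in the main block, since it could then be isotoped into the handlebody $Y$. So suppose $T$ is a cycle of essential annuli in the blocks.

Let $\Phi$ be a one-holed torus added at an end of $\eta_j$. Suppose a curve of $T$ meets $\Phi$ essentially. In every block other than that of $\epsilon_j$, the region over $\Phi$ is a product. So $T$ passes vertically through those blocks and preserves its set of slopes in $\Phi$, apart from one application of the figure-eight monodromy in each period. In the block of $\epsilon_j$, it either passes vertically or turns back with both ends parallel to $\epsilon_j$.

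Follow $T$ once around, or between two consecutive turns. We obtain a nonempty finite set of slopes invariant under a nonzero power of the monodromy. This is impossible, because the monodromy is Anosov.

So the curves of $T$ miss all these one-holed tori. In particular, none is parallel to an $\epsilon_j$, and $T$ passes vertically through all their blocks. By the choice of the arcs, each curve of $T$ is parallel to $K$ or can be isotoped out of $R$.

If one curve is parallel to $K$, then all are, and $T$ is boundary parallel. Otherwise, the annuli of $T$ in the main block can be isotoped into $X$. Curves of $\Sigma$ that are isotopic in $S$ are isotopic in $\Sigma$, since $S\setminus\Sigma$ is connected and has positive genus. Hence $T$ is homotopic into $Y$. This is impossible, because $\pi_1Y$ is free. ∎

Propositions 7.2 and 7.3 complete the proof of Theorem A.

## 8. Proofs of the corollaries

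**Corollary B.** Write $MS(K)=\Delta(\mathcal P)$, let $d$ be its diameter, and fix $a\in\mathcal P$. Each vertex has a representative $y$ with $a\le y\le\tau^da$.

The terms of $y$ lie in a maximal chain of $\Lambda$. This chain dissects the polygons into $N$ orbits of cells of the kinds listed in (C1). The standard count of quadrangulations gives $\frac1{2n+1}\binom{3n}{n}$ such dissections in type $A_n$ and $\binom{3n-2}{n-1}$ in type $B_n$. Both numbers are at most $7^n$.

For a cell $Q$, let $h_Q(y)$ be the largest $m$ such that $Q$ lies in the lower part of $y_m$. The dissection and these $N$ integers determine $y$. Moreover, $h_Q(a)\le h_Q(y)\le h_Q(a)+d$. So the number of vertices is at most $(7(d+1))^N$, which is at most $(42g)^N$ by [CS].

If $N\ge2$, then $N\le\log_2\rho$ by [Ju], and the bound follows. If $N=1$, there is one vertex. ∎

**Corollary C.** The link of a nonempty face is a join of order complexes of open intervals $(a,c)$ of $\mathcal L$. If $c$ is not the join of the atoms of $[a,c]$, this order complex is contractible by the crosscut theorem [Bj].

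Otherwise, $[a,c]$ is a whole interval of $\Lambda^\infty$. Indeed, the toral atoms lie in one toral interval by Lemma 4.2, and the rigid atoms change separate coordinates. So $[a,c]$ is a product of noncrossing partition lattices and is shellable [Re]. Thus every link has reduced homology only in its top dimension. Since $MS(K)$ is contractible [PS], it is Cohen–Macaulay.

The facets containing a face of codimension one correspond to the middle elements of an interval of rank two. By (C1), such an interval lies in a lattice of type $A_1\times A_1$, $A_2$ or $B_2$. These have two, three and four middle elements.

Suppose there are always at most two. By Lemma 2.3, two covers $b,c$ of $a$ in $\mathcal L_0$ lie below $\tau a$. The interval $[a,b\vee c]$ is a product as above with no factor of rank greater than one, so it has four elements. The dual statement also holds. Hence $\mathcal L_0$ is modular and has no covering diamond, so it is distributive [Gr].

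A periodic full chain crosses each prime ideal once, so the prime ideals form $N$ orbits under $\tau$, each of them nested. Birkhoff's representation therefore embeds $\mathcal L_0$ as a sublattice of $\mathbb Z^N$, with $\tau$ adding $(1,\dots,1)$.

Suppose $y\in\mathbb Z^N$ satisfies all difference inequalities that hold on $\mathcal L_0$. For all $i,j$, choose $a^{ij}\in\mathcal L_0$ with $a^{ij}_i=y_i$ and $a^{ij}_j\le y_j$. Then $y=\bigvee_i\bigwedge_j a^{ij}\in\mathcal L_0$. So $MS(K)$ is an alcoved polytope. All alcoved polytopes occur by Theorem A. ∎

**Corollary D.** For $N=2$, the decreasing sequences modulo $\tau$ form a star with one infinite ray for each middle element $q\in\Lambda$. The vertex at distance $s$ on this ray has $s$ terms equal to $q$. At that vertex,
$$h_e-h_f=s\,(1-[f\in q]-[e\in q]),$$
where the brackets are $1$ or $0$ according as the condition holds. Type $A_1\times A_1$ gives paths.

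In type $A_2$, each middle state contains one pair of opposite sides. The inequality for a pair of adjacent sides bounds exactly one ray. So the three leg lengths are arbitrary, and any other connected subgraph is a path.

In type $B_2$, each middle state contains exactly one orbit of sides. The inequality for $(f,e)$ bounds the two rays containing neither $f$ nor $e$. The four leg lengths are thus the row and column minima of the positive $2\times2$ matrix $(\kappa_{fe})$. These are exactly the quadruples of positive integers whose two smallest entries agree. ∎

## References

[AZ] I. Agol and Y. Zhang, *Guts in sutured decompositions and the Thurston norm*, arXiv:2203.12095.

[Bj] A. Björner, *Topological methods*, in Handbook of Combinatorics, Elsevier, 1995.

[CS] X. Chen and W. Shen, *A linear bound on the diameter of the Kakimizu complex for hyperbolic knots*, arXiv:2508.03353.

[Fe] S. Fenley, *Quasi-Fuchsian Seifert surfaces*, Math. Z. 228 (1998).

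[FHS] M. Freedman, J. Hass and P. Scott, *Least area incompressible surfaces in 3-manifolds*, Invent. Math. 71 (1983).

[Ga1] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[Ga2] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987).

[Gr] G. Grätzer, *Lattice Theory: Foundation*, Birkhäuser, 2011.

[Ha] T. Haettel, *A link condition for simplicial complexes, and CUB spaces*, arXiv:2211.07857.

[He] J. Hempel, *3-Manifolds*, Princeton University Press, 1976.

[JS] W. Jaco and P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. Amer. Math. Soc. 220 (1979).

[Jo] K. Johannson, *Homotopy Equivalences of 3-Manifolds with Boundaries*, Lecture Notes in Math. 761, 1979.

[Ju] A. Juhász, *Knot Floer homology and Seifert surfaces*, Algebr. Geom. Topol. 8 (2008).

[Ka] O. Kakimizu, *Finding disjoint incompressible spanning surfaces for a link*, Hiroshima Math. J. 22 (1992).

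[LP] T. Lam and A. Postnikov, *Alcoved polytopes I*, Discrete Comput. Geom. 38 (2007).

[PS] P. Przytycki and J. Schultens, *Contractibility of the Kakimizu complex and symmetric Seifert surfaces*, Trans. Amer. Math. Soc. 364 (2012).

[Re] V. Reiner, *Non-crossing partitions for classical reflection groups*, Discrete Math. 177 (1997).

[Sa] M. Sakuma, *Minimal genus Seifert surfaces for special arborescent links*, Osaka J. Math. 31 (1994).

[SS] M. Sakuma and K. Shackleton, *On the distance between two Seifert surfaces of a knot*, Osaka J. Math. 46 (2009).

[Sc] J. Schultens, *The Kakimizu complex is simply connected*, with an appendix by M. Kapovich, J. Topol. 3 (2010).

[St] J. Stallings, *Constructions of fibred knots and links*, Proc. Sympos. Pure Math. 32 (1978).

[Th] W. Thurston, *Three dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982).

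[Ts] Y. Tsutsumi, *Hyperbolic knots with a large number of disjoint minimal genus Seifert surfaces*, Tokyo J. Math. 31 (2008).

[VS] L. Valdez-Sánchez, *The Kakimizu complex for genus one hyperbolic knots in the 3-sphere*, arXiv:2311.09421.

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[Wi] R. Wilson, *Knots with infinitely many incompressible Seifert surfaces*, J. Knot Theory Ramifications 17 (2008).
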